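\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Xcal}{\mathscr{X}}
\newcommand{\Rcal}{\mathscr{R}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\oa}{\mathrm{oa}}

\begin{document}

\title{A uniform Chabauty bound in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
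\subjclass[2020]{Primary 11G35; Secondary 11G10, 11S80, 14G20}
\keywords{Chabauty, Coleman, uniformity, bad reduction, abelian varieties}

\begin{abstract}
Stoll, and Katz, Rabinoff and Zureick-Brown, showed that Chabauty's method gives a bound independent of the reduction type for curves of genus $g$ and rank at most $g-3$. We prove such a theorem in every dimension. Let $X$ be a subvariety of dimension $d$ of a geometrically simple abelian variety $A$ of dimension $n$ over a $p$-adic field $K$, and let $\Gamma\le A(K)$ be a closed subgroup of dimension $r$. If $r+2d<n$, then the size of $X(K)\cap\Gamma$ is bounded in terms of $K$, $d$ and the degree of $X$. Nothing is assumed about $p$ or about the reductions of $X$ and $A$. If $A$ has potentially good reduction, the same holds in the whole Chabauty range $r+d\le n$. More generally, we bound the number of points whose logarithm lies in an algebraic subvariety of $\Lie A$. This gives uniform bounds of Zilber--Pink type for algebraic points of bounded degree, with no dependence on Mordell--Weil ranks.
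\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Uniformity in Chabauty's method}
Let $X$ be a subvariety of an abelian variety $A$ over $\Q$, and let $\Gamma$ be the closure of $A(\Q)$ in $A(\Q_p)$. Chabauty's method \cite{Chabauty} studies $X(\Q)$ through the larger set $X(\Q_p)\cap \Gamma$, which is cut out by $p$-adic integrals. For a curve of genus $g\ge 2$ whose Jacobian has rank less than $g$, Coleman \cite{Coleman} showed that this set has at most $\#X(\F_p)+2g-2$ elements, provided that $p>2g$ is a prime of good reduction.

The least prime of good reduction is unbounded as the curve varies, so Coleman's estimate is not uniform. Stoll \cite{Stoll} saw that one can fix $p$ instead, accept arbitrary reduction, and cover the $p$-adic points by a bounded number of disks and annuli. Integration on an annulus costs two differentials, and the rank condition becomes $r\le g-3$. Stoll treated hyperelliptic curves. Katz, Rabinoff and Zureick-Brown \cite{KRZ} extended his result to all curves, and obtained
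\[
\#X(\Q)\le 84g^2-98g+28\qquad\text{whenever } r\le g-3 .
\]

\subsection{Higher dimension}
Caro and Pasten \cite{CP} proved the first analogue of Coleman's bound for surfaces. It applies to a hyperbolic surface $X\subseteq A$ and a group of rank at most $1$, and it gives
\[
\#X(\Q_p)\cap\Gamma\le \#X(\F_p)+4p\cdot c_1^2(X).
\]
The prime has to be large, $X$ and $A$ need good reduction, and the reductions have to satisfy a further geometric hypothesis. For symmetric powers of curves there is earlier work by Siksek \cite{Siksek}, Park \cite{Park} and Vemulapalli--Wang \cite{VW}. The last of these allows bad reduction for symmetric squares, but its bound is conditional; see \cite{GM}.

In a different direction, the uniform Mordell--Lang theorem of Gao, Ge and K\"uhne \cite{GGK}, which builds on \cite{DGH, Kuhne}, bounds the intersection of $X$ with a group of finite rank. It does not bound $X(\Q_p)\cap\Gamma$, because an infinite closed subgroup of $A(\Q_p)$ is uncountable. Our purpose is to prove a uniform bound for this set, for arbitrary subvarieties and arbitrary reduction.

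\subsection{Results}
Let $K$ be a finite extension of $\Q_p$. The \emph{toric rank} of an abelian variety over $K$ is the dimension of the toric part of its semistable reduction over a finite extension. It is $0$ exactly when the reduction is potentially good. For integers $\tau\ge 0$ and $d\ge 1$ put
\begin{equation}\label{EqnEps}
\epsilon(\tau,d)=\max_{1\le e\le d}\bigl(2\min\{e,\tau\}-e\bigr)=
\begin{cases}
-1 & \text{if }\tau=0,\\
\min\{\tau,d\} & \text{if }\tau\ge 1.
\end{cases}
\end{equation}
We say that a projective variety has \emph{degree at most $\delta$} if it has some projective embedding of degree at most $\delta$ over its ground field.

Our main result is Theorem \ref{ThmMain}. For simple abelian varieties it gives the following.

\begin{theorem}[Main result, simple case]\label{ThmSimple}
Given $K$ and integers $d,\delta\ge 1$, there is a constant $C=C(K,d,\delta)$ with the following property. Let $A$ be a geometrically simple abelian variety over $K$ of dimension $n$ and toric rank $\tau$. Let $X\subseteq A$ be a geometrically integral closed subvariety of dimension $d$ and degree at most $\delta$. Let $\Gamma\le A(K)$ be a closed subgroup of dimension $r$. If
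\[
r+d+\epsilon(\tau,d)<n,
\]
then $\#X(K)\cap\Gamma\le C$. In particular, this bound holds in each of the following cases:
\begin{itemize}
\item[(i)] $r+2d<n$.
\item[(ii)] $r+d\le n$ and $A$ has potentially good reduction.
\end{itemize}
\end{theorem}

\begin{remark}
For $d=1$, condition (i) is the condition $r\le g-3$ of \cite{Stoll,KRZ}. In (ii), the reduction of $X$ is still arbitrary, and the inequality cannot be relaxed. Indeed, let $K=\Q_p$ and let $0$ be a smooth point of $X$. If $r+d>n$, a subgroup of dimension $r$ transverse to $X$ at $0$ meets $X(K)$ in a set of positive dimension.
\end{remark}

For the surfaces considered by Caro and Pasten, only the first Chern number is needed. We call $X\subseteq A$ \emph{hyperbolic} if, over an algebraic closure, it contains no translate of a non-zero abelian subvariety.

\begin{theorem}\label{ThmSurfaces}
Let $X$ be a smooth, geometrically irreducible, hyperbolic closed surface in an abelian variety $A$ over $K$. Let $\Gamma$ be the closure of a finitely generated subgroup of $A(K)$ of rank at most $1$. Suppose that $A$ has potentially good reduction, or that $A$ is geometrically simple of dimension at least $6$. Then $\#X(K)\cap\Gamma$ is bounded by a constant depending only on $K$ and $c_1^2(X)$.
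\end{theorem}

The main theorem allows one to replace the linear space spanned by $\log\Gamma$ by any algebraic subvariety of $\Lie A$ of bounded degree. This leads to statements in which no Mordell--Weil rank appears. In the next one, $X^{\oa}$ is the complement of the anomalous subvarieties of $X$; see Section \ref{SecNotationAV}. For a curve that lies in no translate of a proper abelian subvariety, $X^{\oa}=X$.

\begin{theorem}\label{ThmZP}
Given integers $D,d,\delta\ge1$, there is a constant $C=C(D,d,\delta)$ with the following property. Let $A$ be an abelian variety of dimension $g$ over a number field $F$. Let $X\subseteq A^m$ be a geometrically integral closed subvariety of dimension $d$ and degree at most $\delta$. Let $0\le k<\min\{g,m\}$ satisfy
\[
(g-k)(m-k)>2d .
\]
Then there are at most $C$ points $P=(P_1,\dots,P_m)\in X^{\oa}(F^{alg})$ with $[F(P):\Q]\le D$ whose coordinates generate a group of rank at most $k$.
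\end{theorem}

The case $d=1$, $k=m-1$ reads as follows.

\begin{corollary}
Suppose that $\dim A\ge m+2$. Let $X\subseteq A^m$ be a geometrically integral curve of degree at most $\delta$ that lies in no translate of a proper abelian subvariety. The number of points $P$ of $X$ with $[F(P):\Q]\le D$ and with $\Z$-linearly dependent coordinates is bounded in terms of $D$ and $\delta$ alone.
\end{corollary}

\begin{remark}
Finiteness of such sets, with no restriction on the degree of the points, is part of the Zilber--Pink conjecture. See \cite{HP} for curves and the recent preprint \cite{OAI} for the general abelian case. The point of Theorem \ref{ThmZP} is that the bound does not depend on $A$ or on the height of $X$. Dogra \cite{DograFamilies} studied linearly dependent points on families of curves by $p$-adic integration, and suggested looking for further cases of a $p$-adic Zilber--Pink conjecture. See also Dogra--Pandit \cite{DP}.
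\end{remark}

\begin{remark}[What is not proved]
These results fall short of a full analogue of Coleman's theorem in two respects. First, unlike those of \cite{Coleman,KRZ,CP}, our constants are not explicit. Second, when $\tau\ge 1$ we do not cover the range $r+d\le n\le r+d+\min\{\tau,d\}$, and we do not claim that our condition is optimal in that case.
\end{remark}

\subsection{Sketch of the method: integration on monomial leaves}
The proofs for curves start from a regular or semistable model over the ring of integers. Such models are not known to exist in higher dimension, and we do not use them. We put all the varieties $X$ in one family over $K$, and we make this family toroidal by a theorem of Abramovich, Denef and Karu \cite{ADK}. This takes place in characteristic $0$. By compactness, each $X(K)$ is then covered by a bounded number of \emph{leaves}, that is, level sets of monomials in finitely many fixed polydisks. The leaves play the role of Stoll's annuli. Toroidalization was used for other $p$-adic purposes by Denef \cite{Denef}.

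On a leaf with multiplicative coordinates $z_1,\dots,z_k$, the abelian logarithm has the form
\begin{equation}\label{EqnIntroLog}
F+\sum_{i=1}^k\bigl(a_i\Log z_i+b_i\,v(z_i)\bigr)+c .
\end{equation}
The function $F$ depends only on the polydisk, while the vectors $a_i,b_i,c$ depend on the leaf. For $k=1$ this is the comparison of integrals found in \cite{Stoll,KRZ}, and our proof uses Raynaud's uniformization as in \cite{KRZ}.

Since $F$ is subanalytic, the uniform finiteness properties of subanalytic sets apply to it. The other terms of \eqref{EqnIntroLog} are not subanalytic. However, on a subanalytic cell of dimension $e$ the vector $v(z)$ moves in at most $e$ directions. So \eqref{EqnIntroLog} becomes subanalytic modulo a linear space of dimension at most $2\min\{e,\tau\}$. The resulting equations either lower the dimension of the cell, or they hold on a manifold of dimension $e$. In the first case we conclude by induction. In the second case the Ax--Schanuel theorem applies and gives back $e$ of the lost dimensions. This explains \eqref{EqnEps}. The use of Ax--Schanuel in Chabauty's method follows Dogra \cite{DograUnlikely} and Hast \cite{Hast}.

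%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation}

\subsection{Local fields}
We fix a finite extension $K$ of $\Q_p$, a uniformizer $\varpi$, and inclusions $K\subseteq K^{alg}\subseteq\C_p$. The valuation $v$ is normalized by $v(p)=1$, and $|x|=p^{-v(x)}$. We apply $v$ to tuples coordinatewise. We let $\Log:\C_p^\times\to\C_p$ be the branch of the logarithm with $\Log p=0$. It maps $K^\times$ to $K$.

A \emph{manifold} is a $K$-analytic manifold of pure dimension. The superscript $\an$ denotes the associated rigid or Berkovich space.

\subsection{Abelian varieties}\label{SecNotationAV}
Let $A$ be an abelian variety of dimension $n$ over $K$. The abelian logarithm
\[
\log:A(\C_p)\to\Lie A\otimes\C_p
\]
is the unique homomorphism of Lie groups whose differential is the identity; see \cite[Definition 3.8]{KRZ}. It is functorial in $A$ and it maps $A(K)$ to $\Lie A$. A basis $\eta=(\eta_1,\dots,\eta_n)$ of invariant differentials identifies $\Lie A$ with $K^n$, and then $d\log=\eta$.

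For an irreducible closed subvariety $Y$ of $A\otimes K^{alg}$, let $\langle Y\rangle$ be the smallest abelian subvariety that has a translate containing $Y$. Let $X\subseteq A$ be geometrically integral of dimension $d$. An irreducible $Y\subseteq X\otimes K^{alg}$ is \emph{anomalous} if
\[
\dim Y\ge 1\quad\text{and}\quad \dim\langle Y\rangle<\dim Y+n-d .
\]
Following \cite{BMZ}, we write $X^{\oa}$ for the complement in $X$ of the union of the anomalous subvarieties. The same definition applies over other fields. If $A$ is geometrically simple, then $X^{\oa}=X$.

For an algebraic subset $V$ of the affine space $\Lie A$ and an abelian subvariety $B$ of $A\otimes K^{alg}$, put
\[
\nu_V(B)=\max_{c\in\Lie A\otimes K^{alg}}\dim\bigl(V\cap(c+\Lie B)\bigr).
\]
Thus $\nu_V(B)\le\dim V$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Subanalytic sets and transcendence}

\subsection{Cells}
A subset of $K^N$ is \emph{subanalytic} if it is definable, with parameters, in the field $K$ expanded by all functions given by convergent power series on closed unit polydisks; see \cite{DvdD,Cluckers}. A function is subanalytic if its graph is. These sets are stable under Boolean operations and projections. The restriction of $\Log$ to the units of the valuation ring of $K$ is subanalytic, since it is given by a power series on each of finitely many balls.

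We use Cluckers's cell decomposition \cite[Theorem 2.8]{Cluckers} in the following form. Here $P_l$ is the group of $l$-th powers in $K^\times$.

\begin{theorem}[Cluckers]\label{ThmCells}
Let $Z\subseteq K^N\times K$ and $f_1,\dots,f_k:Z\to K^\times$ be subanalytic. Then $Z$ has a finite partition into sets
\[
\{(x,u)\in T\times K:\ |\alpha(x)|\mathrel{\square_1}|u-\gamma(x)|\mathrel{\square_2}|\beta(x)|,\ \ u-\gamma(x)\in\mu P_l\},
\]
where $T$ is a subanalytic submanifold of $K^N$, the functions $\alpha,\beta:T\to K^\times$ and $\gamma:T\to K$ are subanalytic and analytic, each $\square_i$ is either $<$ or no condition, and $\mu\in K$. On each of these sets,
\[
v(f_i(x,u))=v(h_i(x))+q_i\cdot v\bigl((u-\gamma(x))/\mu\bigr)
\]
with $h_i:T\to K^\times$ subanalytic and $q_i\in\Q$. The last term is omitted when $\mu=0$.
\end{theorem}

For $Z\subseteq K^m\times K^N$ and $\lambda\in K^m$, write $Z_\lambda\subseteq K^N$ for the fibre. We call $Z$ a \emph{family of dimension $e$} if it is subanalytic and each non-empty $Z_\lambda$ is a submanifold of dimension $e$. When $e=0$ we require in addition that each non-empty fibre be a single point.

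\begin{lemma}[Valuations on cells]\label{LemmaCells}
Let $Z\subseteq K^m\times K^N$ and $f:Z\to (K^\times)^k$ be subanalytic. Then $Z$ has a finite partition into sets $W$ of the following kind. The set $W$ is a family of some dimension $e$, and there is a subspace $R\subseteq\Q^k$ with $\dim R\le e$ such that
\[
v(f(\lambda,P))-v(f(\lambda,P'))\in R\qquad\text{for all }\lambda\text{ and all }P,P'\in W_\lambda .
\]
\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. By Theorem \ref{ThmCells} applied to the last variable, we may assume that $Z$ is one of the sets described there. Apply the induction hypothesis to $T$ and $(h_1,\dots,h_k)$. Let $W'\subseteq T$ be one of the resulting pieces, with invariants $e'$ and $R'$, and let $W$ be the part of $Z$ above $W'$.

If $\mu=0$, then $W_\lambda$ is the graph of an analytic function on $W'_\lambda$, and we take $e=e'$ and $R=R'$. If $\mu\ne0$, then $W_\lambda$ is open in $W'_\lambda\times K$, and we take $e=e'+1$ and $R=R'+\Q\cdot(q_1,\dots,q_k)$.
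\end{proof}

\subsection{The Ax--Schanuel theorem}
The following theorem goes back to Ax \cite{Ax}. In this differential form it is a case of \cite[Theorem 3.8]{Kirby}.

\begin{theorem}[Ax, Kirby]\label{ThmAx}
Let $B$ be an abelian variety over an algebraically closed field $\kappa$ of characteristic $0$. Let $y\in B(\kappa[[u_1,\dots,u_e]])$ satisfy $y(0)=0$ and have Jacobian of rank $e$, and let $x$ be its formal logarithm. If $y$ lies in no proper abelian subvariety of $B$, then $\trdeg_\kappa\kappa(x,y)\ge\dim B+e$.
\end{theorem}

\begin{lemma}\label{LemmaAx}
Let $X$ be a closed subvariety of an abelian variety $A$ over $K$. Let $V\subseteq\Lie A$ be an algebraic subset and $L\subseteq \Lie A$ a linear subspace. Let $M$ be a submanifold of $A(K)$ of dimension $e\ge1$ with $M\subseteq X(K)$ and $\log M\subseteq V(K)+L$. Then each point of $M$ lies on an irreducible subvariety $Y\subseteq X\otimes K^{alg}$ with $\dim Y\ge e$ and
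\[
\dim\langle Y\rangle-\nu_V(\langle Y\rangle)\le\dim Y+\dim L-e .
\]
\end{lemma}

\begin{proof}
Put $\kappa=K^{alg}$ and let $P\in M$. After shrinking $M$, parametrize it by convergent power series on a ball in $K^e$, with $0$ mapping to $P$. This gives a point $y\in X(\kappa[[u_1,\dots,u_e]])$ with Jacobian of rank $e$. Its Zariski closure $Y$ is irreducible and contains $M$, and $\dim Y=\trdeg_\kappa\kappa(y)\ge e$. Let $B=\langle Y\rangle$. Theorem \ref{ThmAx} applied to $y-P$ gives
\[
\dim B+e\le\dim Y+\trdeg_\kappa\kappa(\log y).
\]
The set $\log M$ lies in the constructible set $(V+L)\cap(\log P+\Lie B)$. This is the image of
\[
\{(w,l)\in V\times L:\ w\in\log P-l+\Lie B\},
\]
whose fibres over $L$ have dimension at most $\nu_V(B)$. So it has dimension at most $\dim L+\nu_V(B)$. A polynomial that vanishes on $\log M$ vanishes at the power series $\log y$. Hence $\trdeg_\kappa\kappa(\log y)\le\dim L+\nu_V(B)$, and the inequality follows.
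\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Monomial charts}\label{SecCharts}

In this section $\pi:\Xcal\to S$ is a morphism of separated $K$-schemes of finite type, and $\omega$ is an $n$-tuple of global sections of $\Omega^1_{\Xcal/S}$.

\subsection{Charts and leaves}
Let $\D$ be a closed unit polydisk over $K$, with coordinates split in three groups
\[
x=(x_1,\dots,x_a),\qquad y=(y_1,\dots,y_b),\qquad w=(w_1,\dots,w_c).
\]
Let $\D^*\subseteq \D$ be the locus $x_1\cdots x_a\ne0$. Suppose given a basis $z_1,\dots,z_k,t_1,\dots,t_{a-k}$ of the group of Laurent monomials in $x$. Let $\D'\subseteq\D^*$ be the locus where all of $x,y,w$ have absolute value at most $|\varpi|$.

A \emph{leaf} is a non-empty subspace of $\D'$ of the form $\{t=t_0,\ w=w_0\}$, with $t_0,w_0$ defined over $K$. It is smooth, with coordinates $(z,y)$. Its $\C_p$-points are the pairs $(z,y)$ with $|y_l|\le|\varpi|$ for all $l$ and $v(z)\in\Pi$, where $\Pi\subseteq\Q^k$ is a convex set defined by finitely many linear inequalities.

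A \emph{monomial chart} consists of such data together with an analytic map $j:\D^*\to\Xcal^{\an}$ satisfying:
\begin{itemize}
\item[(a)] $j$ is an open immersion into the analytification of a locally closed subscheme of $\Xcal$.
\item[(b)] $\pi\circ j$ is constant on each leaf.
\item[(c)] There are $n$-tuples $g_i,h_l$ of elements of $K\langle x,y,w\rangle[1/(x_1\cdots x_a)]$ such that, on each leaf,
\[
j^*\omega=\sum_{i=1}^k g_i\,\frac{dz_i}{z_i}+\sum_{l=1}^b h_l\,dy_l .
\]
\end{itemize}

\subsection{Existence of charts}
We need the following consequence of \cite[Theorem 1.1]{ADK}.

\begin{theorem}[Abramovich--Denef--Karu]\label{ThmADK}
Let $X_0\to S_0$ be a dominant morphism of integral projective $K$-varieties, and let $U\subseteq X_0$ be a dense open subset. There are birational morphisms $X_1\to X_0$ and $S_1\to S_0$ from smooth projective varieties, a compatible morphism $f:X_1\to S_1$, and strict normal crossings divisors $E\subseteq X_1$ and $E_S\subseteq S_1$, such that:
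\begin{itemize}
\item[(i)] $X_1\smallsetminus E$ maps isomorphically onto an open subset of $U$, and $f^{-1}(E_S)\subseteq E$ as sets.
\item[(ii)] The map $f^*\Omega^1_{S_1}(\log E_S)\to\Omega^1_{X_1}(\log E)$ is injective on the fibre at every point.
\end{itemize}
\end{theorem}

Property (ii) may be checked over $K^{alg}$. There, \cite{ADK} shows that $f$ is given formally locally by monomials. The matrix of exponents has full rank because $f$ is generically smooth, and this gives (ii).

\begin{proposition}[Covering by leaves]\label{PropAtlas}
There are finitely many monomial charts and an integer $N_0$ such that, for every $s\in S(K)$, the set $\Xcal_s(K)$ is a union of at most $N_0$ sets of the form $j(\Lambda(K))$. Here $j$ is one of the charts and $\Lambda$ is a leaf of it lying over $s$.
\end{proposition}

\begin{proof}
We use Noetherian induction on $\Xcal$. We may assume that $\Xcal$ and $S$ are integral and that $\pi$ is dominant. It suffices to cover the points in some dense open subset of $\Xcal$.

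Choose a dense affine open $U\subseteq\Xcal$ mapping into an affine open subset of $S$. Lift $\omega|_U$ to a tuple $\widetilde\omega$ of absolute $1$-forms on $U$. Compactify and apply Theorem \ref{ThmADK}. Let $S^\circ$ be a dense open subset of $S$ over which $S_1\to S_0$ is an isomorphism. We will cover the points of $X_1\smallsetminus E$ lying over $S^\circ$.

Let $P\in X_1(K)$ and $Q=f(P)$. Let $x_1,\dots,x_a$ be local equations for the components of $E$ through $P$. Choose functions $\beta_1,\dots,\beta_m$ near $Q$ such that the $\beta_i-\beta_i(Q)$ are local parameters and $\beta_1\cdots\beta_m$ is a local equation for $E_S$. By (i), each $f^*\beta_i$ is a unit times a monomial in $x$. Hence the multiplicative group generated by the $\beta_i$ has a basis $\beta'_1,\dots,\beta'_m$ with
\[
f^*\beta'_i=c_i\,u_i\,x^{\mu_i},\qquad c_i\in K^\times,\quad u_i(P)=1,\quad \mu_i\in\Z^a,
\]
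where $\mu_1,\dots,\mu_l$ are linearly independent and $\mu_i=0$ for $i>l$.

Let $(q_{hi})$ be a rational right inverse of the matrix with rows $\mu_1,\dots,\mu_l$. In a small analytic neighbourhood of $P$, replace $x_h$ by $x_h\exp(\sum_{i\le l}q_{hi}\Log u_i)$. After this change, $u_1=\dots=u_l=1$.

Put $w_i=u_{l+i}-1$ for $1\le i\le m-l$. By (ii), the $dw_i$ are independent in the fibre of $\Omega^1_{X_1}(\log E)$ at $P$. The $dx_h$ vanish in that fibre, so the $dx_h$ and $dw_i$ together are independent in the cotangent space at $P$. Complete $x,w$ to local coordinates $x,y,w$ centred at $P$.

These coordinates identify a neighbourhood of $P$ with a closed polydisk. We take it so small that:
\begin{itemize}
\item $E$ is defined on it by $x_1\cdots x_a=0$;
\item the coefficients of $\widetilde\omega$ become analytic on it after multiplication by a power of $x_1\cdots x_a$;
\item it maps into a neighbourhood of $Q$ on which $(\beta_1,\dots,\beta_m)$ is an open immersion.
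\end{itemize}
Rescale the coordinates so that it becomes the unit polydisk $\D$. Two points of $\D^*$ then have the same image under $f$ if and only if $x^{\mu_1},\dots,x^{\mu_l}$ and $w$ take the same values at them.

Let $t$ be a basis of the saturation of the group generated by $x^{\mu_1},\dots,x^{\mu_l}$, and complete it by $z$ to a basis of the group of Laurent monomials. The map $\D^*\to(X_1\smallsetminus E)^{\an}\subseteq\Xcal^{\an}$ is now a monomial chart. The values of the $x^{\mu_i}$ determine $t$ up to a bounded number of choices. So the number of leaves over any $s\in S^\circ(K)$ is bounded.

The $K$-points of $\D$ with all coordinates of absolute value at most $|\varpi|$ form an open neighbourhood of $P$ in $X_1(K)$. Removing $E$ from it leaves $\D'(K)$. Since $X_1(K)$ is compact, finitely many of these charts suffice.
\end{proof}

\subsection{Primitives}
\begin{lemma}\label{LemmaPrimitive}
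For each monomial chart there is an $n$-tuple $F$ of analytic functions on $\D'$, subanalytic on $\D'(K)$, with the following property. On every leaf $\Lambda$ where $j^*\omega$ is closed, there are $a_1,\dots,a_k\in K^n$ with
\[
j^*\omega=dF+\sum_{i=1}^k a_i\,\frac{dz_i}{z_i}\quad\text{on }\Lambda .
\]
\end{lemma}

\begin{proof}
For this proof put $z_{k+l}=y_l$ and $g_{k+l}=y_lh_l$, so that $j^*\omega=\sum_{i\le k+b}g_i\,dz_i/z_i$ on leaves. Each monomial in $x^{\pm1},y,w$ can be written uniquely as $z^\alpha t^\beta w^\gamma$ with $\alpha\in\Z^{k+b}$. Expand $g_i=\sum g_{i,\alpha,\beta,\gamma}\,z^\alpha t^\beta w^\gamma$. For $\alpha\neq0$ let $i(\alpha)$ be the least index with $\alpha_{i(\alpha)}\ne0$, and define
\[
F=\sum_{\alpha\ne0,\ \beta,\ \gamma}\frac{g_{i(\alpha),\alpha,\beta,\gamma}}{\alpha_{i(\alpha)}}\;z^\alpha t^\beta w^\gamma .
\]
After multiplication by a fixed power of $x_1\cdots x_a$, this is a power series in $x,y,w$. Its coefficients grow at most linearly with the degree, because $|1/h|\le h$ for each positive integer $h$. So it converges on the closed polydisk of radius $|\varpi|$. Hence $F$ is analytic on $\D'$ and subanalytic on $\D'(K)$.

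On a leaf $\Lambda$, substitute $t=t_0$, $w=w_0$ and collect terms, which gives $g_i=\sum_\alpha g_{i,\alpha}z^\alpha$. These expansions are unique, since $\Lambda$ contains a product of circles over $\C_p$. If $j^*\omega$ is closed on $\Lambda$, then $\alpha_hg_{i,\alpha}=\alpha_ig_{h,\alpha}$ for all $h,i,\alpha$. Taking $i=i(\alpha)$ we find $z_h\,\partial F/\partial z_h=g_h-g_{h,0}$ for every $h$. Since $g_{h,0}=0$ for $h>k$, we can take $a_i=g_{i,0}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The abelian logarithm}

Let $A$ be an abelian variety over $K$ of dimension $n$ and toric rank $\tau$. Fix a basis $\eta$ of invariant differentials, so that $\Lie A=K^n$.

\subsection{Uniformization}
We recall Raynaud's uniformization over $\C_p$; see \cite[\S1]{BL}, \cite[\S6.5]{Berkovich} and \cite[\S3]{KRZ}. There is an extension
\[
1\to\Gm^\tau\to G\to B\to 1,
\]
with $B$ an abelian variety of good reduction, and an analytic homomorphism $\rho:G^{\an}\to A^{\an}$. The map $\rho$ is a local isomorphism and a topological covering of Berkovich spaces. The extension is the push-out of an extension of smooth formal groups over the valuation ring of $\C_p$.

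Let $G_+$ and $B_+$ be the corresponding kernels of reduction. They are open unit polydisks. The map $G_+\to B_+$ has an analytic section $\sigma$ preserving the identity. The group $G_+$ contains the points of $\Gm^\tau$ that reduce to $1$.

Consider the homomorphism $\log\circ\rho:G(\C_p)\to\C_p^n$. On $G_+$ it is the logarithm of the formal group, so it is analytic there. Indeed, the two homomorphisms agree near the identity, and the $p^h$-th powers of any point of $G_+(\C_p)$ tend to the identity.

For the same reason, and because $\log\circ\rho$ kills roots of unity, its restriction to the units in the $i$-th factor of $\Gm^\tau$ is $u\mapsto\alpha_i\Log u$ for some $\alpha_i\in\C_p^n$. The difference between these two homomorphisms on $\C_p^\times$ factors through $v:\C_p^\times\to\Q$. Therefore
\begin{equation}\label{EqnTorus}
\log\rho(u_1,\dots,u_\tau)=\sum_{i=1}^\tau\bigl(\alpha_i\Log u_i+\beta_i\,v(u_i)\bigr)
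\end{equation}
for certain $\beta_i\in\C_p^n$. Let $H_A\subseteq\C_p^n$ be the span of the $\alpha_i$ and $\beta_i$. Then $\dim H_A\le2\tau$.

\subsection{Annuli}
By a \emph{closed annulus} we mean a space $\Rcal=\{0\le v(u)\le\ell\}$ over $\C_p$ with $\ell\in\Q_{\ge0}$. The case $\ell=0$ is allowed. The next lemma is the comparison of \cite[\S7]{Stoll} and \cite[\S3]{KRZ}, for an annulus that need not lie on an algebraic curve.

\begin{lemma}\label{LemmaAnnulus}
Let $\psi:\Rcal\to A^{\an}$ be an analytic map from a closed annulus. There are an $n$-tuple $\Psi$ of analytic functions on $\Rcal$ and vectors $a,b\in H_A$ such that
\[
\log\psi(u)=\Psi(u)+a\Log u+b\,v(u)\qquad\text{for all }u\in\Rcal(\C_p).
\]
\end{lemma}

\begin{proof}
After a translation we may assume $\psi(1)=0$. The Berkovich space $\Rcal$ is simply connected, so $\psi$ lifts to $\widetilde\psi:\Rcal\to G^{\an}$ with $\widetilde\psi(1)=1$. Let $\phi:\Rcal\to B^{\an}$ be the induced map.

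We claim that $\phi$ lands in $B_+$. For a Berkovich point $\xi$ of $\Rcal$, the residue field of the completed residue field $\mathscr{H}(\xi)$ is either $\F_p^{alg}$ or a rational function field in one variable over it. The reduction of $B$ contains no rational curve, so $\phi(\xi)$ reduces to a closed point. The fibres of the reduction map over closed points are open and disjoint. As $\Rcal$ is connected, the claim follows.

The map $\widetilde\psi\cdot(\sigma\circ\phi)^{-1}$ takes values in $\Gm^\tau$ and sends $1$ to $1$. An invertible function on $\Rcal$ with value $1$ at $u=1$ has the form $u^m(1+h)$, with $m\in\Z$ and $\sup|h|<1$. Hence
\[
\widetilde\psi(u)=(u^{m_1},\dots,u^{m_\tau})\cdot\theta(u)
\]
for an analytic map $\theta:\Rcal\to G_+$. Take $\Psi=\log\circ\rho\circ\theta$ and apply \eqref{EqnTorus}.
\end{proof}

\subsection{Leaves}
We return to the setting of Section \ref{SecCharts}. Let $j$ be a monomial chart and let $F$ be as in Lemma \ref{LemmaPrimitive}.

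\begin{proposition}[The logarithm on a leaf]\label{PropLog}
Let $s\in S(K)$, and let $\iota:\Xcal_s\to A$ be a morphism such that $\iota^*\eta$ is the restriction of $\omega$. Let $\Lambda$ be a leaf over $s$. There are $a_i,b_i\in H_A\cap K^n$ and $c\in K^n$ such that, on $\Lambda(K)$,
\[
\log\circ\,\iota\circ j=F+\sum_{i=1}^k\bigl(a_i\Log z_i+b_i\,v(z_i)\bigr)+c .
\]
\end{proposition}

\begin{proof}
The forms $\eta$ are closed, so Lemma \ref{LemmaPrimitive} applies to $\Lambda$ and provides $a_1,\dots,a_k\in K^n$. On $\Lambda(\C_p)$ define
\[
\Delta=\log\circ\,\iota\circ j-F-\sum_{i=1}^k a_i\Log z_i .
\]
Consider an analytic map from a closed annulus $\Rcal$ to $\Lambda$ of the form
\begin{equation}\label{EqnPath}
u\mapsto\bigl(z^0_1u^{m_1},\dots,z^0_ku^{m_k},\ y(u)\bigr),\qquad m\in\Z^k .
\end{equation}
Apply Lemma \ref{LemmaAnnulus} to its composition with $\iota\circ j$, and differentiate. On $\Rcal$ we get
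\[
d\Psi+a\,\frac{du}{u}=dF+\Bigl(\sum_i m_ia_i\Bigr)\frac{du}{u}.
\]
Comparing Laurent coefficients shows that $a=\sum_im_ia_i$ and that $\Psi-F$ is constant. So, along \eqref{EqnPath},
\begin{equation}\label{EqnAlong}
\sum_im_ia_i\in H_A\qquad\text{and}\qquad\Delta=b\,v(u)+\text{constant},\quad\text{with }b\in H_A .
\end{equation}

First take $\Rcal=\{|u|=1\}$, with $m$ a standard basis vector and $y(u)$ constant. By \eqref{EqnAlong}, each $a_i$ lies in $H_A$, and $\Delta$ does not change when $z_i$ is multiplied by a unit.

Next take $\Rcal=\{|u|=1\}$, $m=0$, and $y_l(u)=y'+\varpi u$ with $|y'|\le|\varpi|$, the other coordinates being constant. The residue field of $\C_p$ is infinite, so any two points of the disk $|y_l|\le|\varpi|$ lie on one such circle. Hence $\Delta$ does not depend on $y$. It is therefore a function of $v(z)\in\Pi$.

Given two points of $\Pi$, write their difference as $\ell m$ with $m\in\Z^k$ and $\ell\in\Q_{\ge0}$. Since $\Pi$ is convex, the segment between them is traced by a map \eqref{EqnPath}. By \eqref{EqnAlong}, $\Delta$ is affine on this segment and its increments lie in $H_A$. Thus $\Delta:\Pi\to\C_p^n$ preserves rational convex combinations. So it extends to a $\Q$-affine map on the affine span of $\Pi$, whose linear part has values in $H_A$.

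Finally, $\Delta$ takes values in $K^n$ on $\Lambda(K)$. Restrict the affine map to the affine span of the vectors $v(z)$ of points of $\Lambda(K)$, and extend its linear part by zero on a complementary subspace of $\Q^k$. This gives the $b_i$ and $c$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The main result}

\subsection{Statement and first steps}
Let $A$ be an abelian variety over $K$ of toric rank $\tau$, let $X\subseteq A$ be a closed subvariety, and let $V\subseteq\Lie A$ be a non-empty algebraic subset. An irreducible subvariety $Y\subseteq X\otimes K^{alg}$ is \emph{exceptional} if $\dim Y\ge1$ and
\begin{equation}\label{EqnExceptional}
\dim\langle Y\rangle-\nu_V(\langle Y\rangle)\le\dim Y+\epsilon(\tau,\dim Y).
\end{equation}
Let $\Sigma(X,V)$ be the set of points $P\in X(K)$ with $\log P\in V$ that lie on no exceptional subvariety.

\begin{theorem}[Main result]\label{ThmMain}
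Given $K$ and integers $n,d,\delta\ge1$, there is a constant $C=C(K,n,d,\delta)$ with the following property. Let $A$ be an abelian variety of dimension $n$ over $K$. Let $X\subseteq A$ be a geometrically integral closed subvariety of dimension $d$ and degree at most $\delta$. Let $V\subseteq\Lie A$ be defined by polynomials over $K$ of degree at most $\delta$. Then $\#\Sigma(X,V)\le C$.
\end{theorem}

The abelian varieties do not have to be put in a family. It is enough to do this for $X$ and its differentials.

\begin{lemma}\label{LemmaFamily}
Given $n,d,\delta$, there are a projective morphism $\pi:\Xcal\to S$ of separated $K$-schemes of finite type and a tuple $\omega\in H^0(\Xcal,\Omega^1_{\Xcal/S})^n$ with the following property. Let $X$ be a geometrically integral projective $K$-variety of dimension $d$ and degree at most $\delta$, equipped with an $n$-tuple of elements of $H^0(X,\Omega^1_{X/K})$. Then this pair is isomorphic to the fibre of $(\Xcal,\omega)$ over a point of $S(K)$. Moreover, $\dim H^0(X,\Omega^1_{X/K})\le n_0$ for some $n_0=n_0(d,\delta)$.
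\end{lemma}

\begin{proof}
The linear span of $X$ has dimension less than $d+\delta$, so we may assume $X\subseteq\mathbb{P}^{d+\delta}$. Geometrically integral subvarieties of bounded degree have only finitely many Hilbert polynomials \cite[Expos\'e XIII, 6.11]{SGA6}. Hence they are all fibres of the universal family over a finite union of Hilbert schemes, which is defined over $\Q$.

By generic flatness and cohomology and base change, the base has a finite stratification such that, on each stratum, the direct image of the sheaf of relative differentials is free and commutes with base change. Let $n_0$ be the largest of the ranks. Let $S$ be the disjoint union, over the strata, of the total spaces of the $n$-th powers of these bundles, base changed to $K$. Take for $\omega$ the tautological tuple.
\end{proof}

For the rest of the proof, fix $n,d,\delta$ and a family as in Lemma \ref{LemmaFamily}. An \emph{instance} consists of $(A,X,V)$ as in Theorem \ref{ThmMain}, a basis $\eta$ of invariant differentials on $A$, a point $s\in S(K)$, and an identification of $(X,\eta|_X)$ with the fibre of $(\Xcal,\omega)$ over $s$. Every triple $(A,X,V)$ extends to an instance.

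\subsection{Bounds on cells}
Fix a monomial chart $j$ for $(\Xcal,\omega)$, and let $F$ be as in Lemma \ref{LemmaPrimitive}.

\begin{proposition}\label{PropKey}
Let $Z\subseteq K^m\times\D'(K)$ be a family of dimension $e$. There is a constant $C(Z)$ such that
\[
\#\bigl(\Sigma(X,V)\cap j(Z_\lambda)\bigr)\le C(Z)
\]
for every instance and every $\lambda\in K^m$ for which $Z_\lambda$ lies in a leaf over $s$.
\end{proposition}

\begin{proof}
We use induction on $e$, for all $m$ and $Z$ at once. If $e=0$ we take $C(Z)=1$. Let $e\ge 1$.

\emph{Step 1: most valuations are constant.} Apply Lemma \ref{LemmaCells} to $Z$ and the functions $z_1,\dots,z_k$. The pieces are families of dimension at most $e$. Those of smaller dimension are covered by the induction hypothesis. So we may assume that there is a subspace $R\subseteq\Q^k$ with $\dim R\le e$ that contains $v(z(P))-v(z(P'))$ whenever $P,P'$ lie in the same fibre of $Z$.

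Put $k'=k-\dim R$. Choose a basis $\zeta_1,\dots,\zeta_k$ of the group of Laurent monomials in $z$ such that the exponents of $\zeta_1,\dots,\zeta_{k'}$ annihilate $R$. Then $v(\zeta_i)$ is constant on each fibre of $Z$ for $i\le k'$. This basis depends only on $Z$.

\emph{Step 2: a subanalytic condition.} Take an instance, and let $\lambda$ be such that $Z_\lambda$ is non-empty and lies in a leaf over $s$. Rewrite Proposition \ref{PropLog} in the new basis. On $Z_\lambda$ it gives
\[
\log\circ j=F+\sum_{i=1}^k\bigl(a_i\Log\zeta_i+b_i\,v(\zeta_i)\bigr)+c,\qquad a_i,b_i\in H_A\cap K^n .
\]
Let $L\subseteq K^n$ be the span of the $a_i$ and $b_i$ with $i>k'$. There are at most $2e$ of these vectors, and they lie in $H_A$. Hence
\begin{equation}\label{EqnDimL}
\dim L\le2\min\{e,\tau\}.
\end{equation}
Choose $P_0\in Z_\lambda$. For a suitable $c'\in K^n$ and all $P\in Z_\lambda$ we have
\[
\log j(P)\equiv\Phi(P)\pmod L,\qquad\text{where}\quad
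\Phi(P)=F(P)+\sum_{i\le k'}a_i\Log\frac{\zeta_i(P)}{\zeta_i(P_0)}+c'.
\]
In this formula, $\Log$ is evaluated only at units. Put
\[
M=\{P\in Z_\lambda:\ \Phi(P)\in V(K)+L\}=\{P\in Z_\lambda:\ \log j(P)\in V(K)+L\}.
\]
By the second description, $\Sigma(X,V)\cap j(Z_\lambda)\subseteq j(M)$.

By the first description, $M$ is a fibre of a subanalytic set $Z'\subseteq K^{m'}\times\D'(K)$ that depends only on $Z$, and not on the instance or on $\lambda$. The parameters of $Z'$ are $\lambda$, a point $P_0\in Z_\lambda$, the vectors $a_i,b_i,c'$, and the coefficients of $\binom{n+\delta}{n}$ polynomials of degree at most $\delta$ that define $V$.

\emph{Step 3: the dimension drops.} Partition $Z'$ into finitely many families by Lemma \ref{LemmaCells}. They have dimension at most $e$, since each fibre of $Z'$ lies in a fibre of $Z$. By the induction hypothesis, the pieces of smaller dimension contribute a bounded number of points to $\Sigma(X,V)\cap j(M)$.

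Let $M'$ be the part of $M$ lying in a piece of dimension $e$, and suppose that it is non-empty. Then $j(M')\subseteq X(K)$ is a submanifold of $A(K)$ of dimension $e$, and its logarithm lies in $V(K)+L$. By Lemma \ref{LemmaAx} and \eqref{EqnDimL}, each point of $j(M')$ lies on an irreducible $Y\subseteq X\otimes K^{alg}$ with $\dim Y\ge e\ge1$ and
\[
\dim\langle Y\rangle-\nu_V(\langle Y\rangle)\le\dim Y+2\min\{e,\tau\}-e\le\dim Y+\epsilon(\tau,\dim Y).
\]
The last inequality is \eqref{EqnEps}. So $Y$ is exceptional, and $j(M')$ contains no point of $\Sigma(X,V)$.
\end{proof}

\subsection{Adding over leaves}
\begin{proof}[Proof of Theorem \ref{ThmMain}]
Apply Proposition \ref{PropAtlas} to the family of Lemma \ref{LemmaFamily}. For each of the finitely many charts, the sets $\Lambda(K)$ are the fibres of a subanalytic set with parameters $(t_0,w_0)$. This set is a family of dimension $k+b$. By Proposition \ref{PropKey} there is a constant $C_1$ such that, in every instance, each leaf over $s$ contributes at most $C_1$ points to $\Sigma(X,V)$. Since $X(K)$ is covered by at most $N_0$ such leaves, $\#\Sigma(X,V)\le N_0C_1$.
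\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications}

\subsection{Non-anomalous points}
Let $X\subseteq A$ be geometrically integral of dimension $d$ and degree at most $\delta$. We first observe that
\begin{equation}\label{EqnBoundn}
\langle X\rangle=A\otimes K^{alg}\quad\text{implies}\quad\dim A\le n_0(d,\delta).
\end{equation}
Indeed, some sum map $X^h\to A$ is then dominant, hence generically smooth. So a non-zero invariant differential on $A$ cannot restrict to zero on $X$, and Lemma \ref{LemmaFamily} applies.

\begin{corollary}\label{CoroOA}
Let $A$, $X$, $V$ be as in Theorem \ref{ThmMain}, and let $\tau$ be the toric rank of $A$. If
\[
\dim V+d+\epsilon(\tau,d)<n,
\]
then the number of points $P\in X^{\oa}(K)$ with $\log P\in V$ is bounded in terms of $K$, $d$ and $\delta$.
\end{corollary}

\begin{proof}
Let $Y$ be exceptional. As $\epsilon$ is non-decreasing in its second argument, \eqref{EqnExceptional} gives
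\[
\dim\langle Y\rangle\le\dim Y+\epsilon(\tau,d)+\dim V<\dim Y+n-d .
\]
So $Y$ is anomalous, and the points in question lie in $\Sigma(X,V)$. If there is any such point, then $X$ is not itself anomalous. Hence $\langle X\rangle=A\otimes K^{alg}$, and $n\le n_0(d,\delta)$ by \eqref{EqnBoundn}. Now apply Theorem \ref{ThmMain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSimple}]
The group $\log\Gamma$ is a $\Z_p$-module of rank $r$, so its $K$-span $V$ has dimension at most $r$. Since $A$ is geometrically simple, $X^{\oa}=X$, and Corollary \ref{CoroOA} applies. Cases (i) and (ii) follow from $\epsilon(\tau,d)\le d$ and $\epsilon(0,d)=-1$.
\end{proof}

\subsection{Hyperbolic surfaces}
\begin{proof}[Proof of Theorem \ref{ThmSurfaces}]
The surface $X$ has finite stabilizer, so it is of general type \cite[Theorem 10.9]{Ueno}. It contains no rational curve, so its canonical divisor $K_X$ is ample. Also $K_X$ is globally generated, because $\Omega^1_X$ is. Therefore $5K_X$ is very ample \cite[Example 1.8.23]{Lazarsfeld}, and $X$ has degree at most $\delta=25c_1^2(X)$.

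If $A$ is geometrically simple of dimension at least $6$, we apply Theorem \ref{ThmSimple}(i).

Suppose that $A$ has potentially good reduction. We may assume that $X(K)\cap\Gamma$ is non-empty and, after a translation, that it contains $0$. Replace $A$ by $\langle X\rangle$, which is defined over $K$ and has potentially good reduction, and replace $\Gamma$ by its intersection with $\langle X\rangle$. Then $\dim A\le n_0(2,\delta)$ by \eqref{EqnBoundn}.

Let $V$ be the $K$-span of $\log\Gamma$, so that $\dim V\le1$. As $\tau=0$, an exceptional subvariety $Y$ would satisfy $\dim\langle Y\rangle\le\dim Y$. It would then be a translate of a non-zero abelian subvariety, which is impossible because $X$ is hyperbolic. So $X(K)\cap\Gamma\subseteq\Sigma(X,V)$, and Theorem \ref{ThmMain} applies.
\end{proof}

\subsection{Algebraic points with dependent coordinates}
\begin{proof}[Proof of Theorem \ref{ThmZP}]
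We may assume that there is at least one point to count, so that $[F:\Q]\le D$. Let $K$ be the compositum of all extensions of $\Q_2$ of degree at most $D$. It is a finite extension of $\Q_2$ that depends only on $D$. Fix an embedding $F^{alg}\to K^{alg}$. It maps $F$ into $K$, and it maps the points to be counted injectively into $X(K)$.

These points remain in $X^{\oa}$ over $K^{alg}$. Indeed, suppose that an algebraic point $P$ lies on an anomalous subvariety $Y$ over $K^{alg}$. The abelian subvariety $\langle Y\rangle$ is defined over $F^{alg}$. So any component of $X\cap(P+\langle Y\rangle)$ containing $Y$ is defined over $F^{alg}$, and it is anomalous too.

In particular $X$ is not anomalous, so $gm\le n_0(d,\delta)$ by \eqref{EqnBoundn}. Identify $\Lie(A^m)\otimes K$ with the space of $g\times m$ matrices, and let $V$ be the variety of matrices of rank at most $k$. It is defined by minors of degree $k+1\le n_0(d,\delta)$. Its codimension is $(g-k)(m-k)>2d$, so
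\[
\dim V+d+\epsilon(\tau,d)<gm
\]
whatever the toric rank $\tau$ of $A^m$ over $K$ may be.

If $P_1,\dots,P_m$ generate a group of rank at most $k$, their logarithms span a space of dimension at most $k$. Thus $\log P\in V$. The theorem now follows from Corollary \ref{CoroOA}, with $\max\{\delta,n_0(d,\delta)\}$ in place of $\delta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
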